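\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sect}[1]{\vspace{0.3in}\noindent{\large\bf #1}\par\vspace{0.15in}}
\newcommand{\stat}[2]{\par\medskip\noindent{\bf #1.}\ \ {\it #2}\par\medskip}
\newcommand{\pf}{\noindent{\it Proof.}\ \ }
\newcommand{\qed}{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}
{\LARGE\bf Blow-up Solutions of the Yamabe Equation\\[0.08in]
with Optimal Vanishing Order\\[0.12in]
of the Weyl Tensor}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.2in}

\begin{abstract}
\noindent Let $\ell=6$ for $25\le n\le 29$, $\ell=4$ for $30\le n\le 51$, and $\ell=2$ for $n\ge 52$. We construct smooth metrics on $S^n$ for which solutions of the Yamabe equation blow up, although the $\ell$-jet of the Weyl tensor vanishes nowhere. We also prove that, for every smooth metric, the $(\ell-1)$-jet of the Weyl tensor vanishes at each blow-up point. This gives the exact order of vanishing in all the dimensions in which Schoen's Weyl vanishing conjecture fails, and solves a problem of Gong and Y.Y. Li.
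\end{abstract}

\noindent KEY WORDS: Yamabe equation, blow-up, Weyl tensor, compactness.\\
2020 AMS MS CLASSIFICATIONS: Primary 53C21; Secondary 35B44, 35J61.

\sect{1. \ Introduction}

For every $n\ge 25$ we determine how many derivatives of the Weyl tensor $W_g$ have to vanish at a point where positive solutions of the equation
\[
\Delta_g u-c_nR_g\,u+n(n-2)\,u^{\frac{n+2}{n-2}}=0,\qquad c_n=\frac{n-2}{4(n-1)},\tag{1.1}
\]
blow up. Here $g$ is a fixed smooth metric on an $n$-manifold $M$, and $R_g$ is its scalar curvature. We call $x_0\in M$ a {\it blow-up point} if there are positive solutions $u_k$ on $M$ and points $x_k\to x_0$ with $u_k(x_k)\to\infty$. The answer is given by the number
\[
\ell=\ell(n):=\begin{cases}6&\text{for }25\le n\le 29,\\ 4&\text{for }30\le n\le 51,\\ 2&\text{for }n\ge 52.\end{cases}\tag{1.2}
\]

\stat{Theorem 1.3}{Let $n\ge 25$. Every $C^\infty$-neighborhood of the round metric on $S^n$ contains a smooth metric $g$ such that
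$$|W_g|+|\nabla W_g|+\cdots+|\nabla^{\ell}W_g|>0\quad\text{everywhere on }S^n,$$
and equation (1.1) has a blow-up point.}

\stat{Theorem 1.4}{Let $(M,g)$ be a smooth Riemannian manifold of dimension $n\ge25$, not necessarily compact. At every blow-up point we have
$$W_g=\nabla W_g=\cdots=\nabla^{\ell-1}W_g=0.$$
In particular, if $M$ is closed and $\sum_{j<\ell}|\nabla^jW_g|>0$ on $M$, then the positive solutions of (1.1) are bounded in $C^{2,\alpha}(M)$.}

The question comes from Schoen's program \cite{S} on compactness for the Yamabe problem. He conjectured that $\nabla^jW_g=0$ at a blow-up point for all $j\le (n-6)/2$. After the work of Li and Zhu \cite{LZhu}, Druet \cite{D}, Marques \cite{M1}, and Li and Zhang \cite{LZ2,LZ3}, this was proved for $n\le24$ by Khuri, Marques and Schoen \cite{KMS}. Compactness fails for $n\ge52$ by Brendle \cite{B}, and for $25\le n\le51$ by Brendle and Marques \cite{BM}. In those examples the Weyl tensor vanishes to infinite order at the blow-up point. Marques \cite{M2} then disproved the vanishing conjecture itself for $n\geq25$. His examples have $\sum_{j\le \ell+1}|\nabla^jW_g|>0$.

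In the other direction, compactness is known under the condition $|W_g|+|\nabla W_g|>0$ in all these dimensions, and under $|W_g|+|\nabla W_g|+|\nabla^2W_g|>0$ when $n\le51$ (see the account in \cite{GL}). Gong and Li \cite[Problem 2]{GL} ask about the cases left between these results and those of Marques. They single out the question whether $|W_g|+|\nabla W_g|+|\nabla^2W_g|>0$ implies compactness when $n\ge52$.

Theorem 1.3 answers this question in the negative, and lowers the order in \cite{M2} by one in every dimension. Theorem 1.4 raises the known order from $2$ to $3$ for $30\le n\le51$, and from $2$ to $5$ for $25\le n\le29$. No case remains between the two theorems.

The dimension $30$ also appears in recent work of Han, Jiang, Wang, Xiong and Zhang \cite{H1,H2}, as the threshold for isolated singularities of (1.1). We expect that part of Proposition 2.9 below (degrees at most $6$, with $n\le29$) overlaps with their analysis. Their results are not used here.

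Our construction resembles that of Leung \cite{L} for the conformal scalar curvature equation. Concentric bubbles are too rigid to violate the expected estimate, so he moves the centers away from the singular point. The coefficient is then changed on disjoint balls shrinking to that point, one for each bubble. Each bubble is made so thin that the coefficient stays regular in the limit.

We meet a similar rigidity. At a point where $\nabla^\ell W_g$ is the first non-zero derivative, the metric is to leading order a homogeneous polynomial of degree $\ell+2$. Such a polynomial cannot balance a bubble centered at that point. We therefore choose it to be independent of one variable, and offset the bubbles along the corresponding axis. At each new center the leading term is unchanged, and the lower order terms needed for the balance can be supplied by a very small local modification. Perturbations on disjoint balls were also used in \cite{AM,B,BM,M2}. The polynomials $f(|y|^2)\Omega$ below are due to Brendle \cite{B}, and the quadratic form $P$ and its decomposition into modes come from \cite{KMS}.

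In section 2 we show that $P$ is positive in degrees up to $\ell+1$. In section 3 we show that it changes sign in degree $\ell+2$, even with a translation-invariant leading term. A single offset bubble is treated in section 4, and Theorem 1.3 is proved in section 5. Theorem 1.4 is proved in section 6. One computation is left to the appendix.

\sect{2. \ A quadratic form on polynomial metrics}

Throughout we write
$$a=\frac{n-2}2,\quad p=\frac{n+2}{n-2},\quad D=\ell+2,\quad \jy=(1+|y|^2)^{1/2},\quad U=\jy^{2-n},$$
$$Z=y\cdot\nabla+a,\qquad \cL=-\Delta-n(n+2)U^{p-1}.$$
Observe that $D<a$. The space $\dot H^1(\R^n)$ carries the inner product $\langle u,w\rangle=\int\nabla u\cdot\nabla w$ and the norm $\|\cdot\|$. We use three known facts.

(i) Every positive solution of $-\Delta u=n(n-2)u^p$ on $\R^n$ has the form $\lambda^{-a}U((\cdot-\xi)/\lambda)$ \cite{CGS}.

(ii) The bounded solutions of $\cL\psi=0$ are spanned by $ZU,\partial_1U,\dots,\partial_nU$. On the orthogonal complement of these functions in $\dot H^1$, the operator $\cL$ is an isomorphism onto the dual space (cf. \cite{BE}).

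(iii) If $g=\exp h$, where $h$ is symmetric, trace-free and small, then \cite{B}
\[
\begin{gathered}
R_g=\partial_i\partial_jh_{ij}+R_2(h)+O\big(|h|^2|\partial^2h|+|h||\partial h|^2\big),\\
R_2(h):=-\partial_i(h_{il}\partial_kh_{kl})+\tfrac12|\dv h|^2-\tfrac14|\partial h|^2.
\end{gathered}\tag{2.1}
\]
For such a metric we put
$$B_h(u,w):=\int\big[(g^{ij}-\delta_{ij})\,\partial_iu\,\partial_jw+c_nR_g\,uw\big].$$

For $d<a$, let $\cV_d$ be the space of symmetric matrices $H=H_2+\cdots+H_d$ on $\R^n$, where $H_j$ is a homogeneous polynomial of degree $j$, such that $\tr H=0$ and $H(y)y=0$. Write $\delta^2H=\partial_i\partial_jH_{ij}$. We see below that $\delta^2H$ involves only spherical harmonics of degree at least two. Hence $\cL\zeta_H=U\delta^2H$ has a unique solution $\zeta_H\in\dot H^1$ with the same property. Define
\[
Q(H,G):=\int_{\R^n}\big(\partial H\cdot\partial G-2\dv H\cdot\dv G\big)U^2+4c_n\int_{\R^n}U\,\delta^2H\;\zeta_G,\tag{2.2}
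\]
\[
P(H)=P_n(H):=\sum_{j,k}(j+k)\,Q(H_j,H_k).\tag{2.3}
\]

Let $r=|y|$ and $\mu_l=l(l+n-2)$. The trace-free symmetric tensors on $S^{n-1}$ have an $L^2$-orthonormal basis of eigentensors $\Theta$ of $\nabla^*\nabla$. They are of three types, each with an index $l\ge2$ (see \cite{RO}).

\begin{itemize}
\item[(T)] $\dv\Theta=0$, and the Cartesian components of $\Theta$ are spherical harmonics of degree $l$. The eigenvalue is $\mu_l-2$.
\item[(V)] $\Theta=\nabla_iX_j+\nabla_jX_i$, where $X$ is a divergence-free tangent field whose Cartesian components are spherical harmonics of degree $l$. The eigenvalue is $\mu_l-n-1$, and $\dv\Theta=-(\mu_l-n+1)X$.
\item[(S)] $\Theta$ is the trace-free Hessian of a spherical harmonic $Y$ of degree $l$. The eigenvalue is $\mu_l-2(n-1)$, and $\dv\Theta=-(n-2)(\sigma-1)\nabla Y$, where $\sigma=\mu_l/(n-1)$.
\end{itemize}

Expand $H_j=r^j\sum_\Theta c_j^\Theta\,\Theta$. In the three cases, $c_j^\Theta$ is proportional to the pairing of $H_j$ with $\Theta$, of $\dv H_j$ with $X$, and of $\delta^2H_j$ with $Y$, respectively. These polynomials have degrees $j$, $j-1$ and $j-2$. So $c_j^\Theta$ can be non-zero only if
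\[
\text{(T) } j\in\{l,l+2,\dots\},\quad\ \text{(V) } j\in\{l+1,l+3,\dots\},\quad\ \text{(S) } j\in\{l+2,l+4,\dots\}.\tag{2.4}
\]
Every term of $Q$ is diagonal in this basis. For $\Theta$ in the basis, and with $\nabla$ the connection of the sphere,
$$\partial(r^j\Theta)\cdot\partial(r^k\Theta)=r^{j+k-2}\big((jk+2)|\Theta|^2+|\nabla\Theta|^2\big),\qquad \dv(r^j\Theta)=r^{j-1}\dv\Theta.$$
Put $A_s=\int_0^\infty r^{n-3+s}U^2\,dr$. In type (V) we have $2\int|\dv\Theta|^2=\mu_l-n+1$. It follows that
\[
Q(r^j\Theta,r^k\Theta)=\begin{cases}(jk+\mu_l)A_{j+k}&\text{in type (T)},\\ jk\,A_{j+k}&\text{in type (V)}.\end{cases}\tag{2.5}
\]
Type (S) is computed in the appendix.

To compare different dimensions, set
$$A_s(b,n):=\Gamma\Big(\frac{b-2+s}2\Big)\Gamma\Big(\frac{n-2-s}2\Big),\qquad\text{so that}\quad\frac{A_{s+2}(b,n)}{A_s(b,n)}=\frac{b-2+s}{n-4-s}.$$
Up to a factor independent of $s$, we have $A_s=A_s(n,n)$. A divergence-free element $H$ of $\cV_d$ on $\R^b$ may be regarded as one on $\R^n$, for any $n\ge b$ with $d<a$. Integrating out the extra variables gives
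\[
P_n(H)=C(b,n)\sum_{j,k}(j+k)A_{j+k}(b,n)\int_{S^{b-1}}\partial H_j\cdot\partial H_k,\qquad C(b,n)>0.\tag{2.6}
\]

\stat{Lemma 2.7}{Let $b\le b'$ and $n\le n'$.

(a) If a matrix $\big(c_{jk}A_{j+k}(b',n')\big)$ is positive definite, so is $\big(c_{jk}A_{j+k}(b,n)\big)$.

(b) For $H$ as in (2.6), $P_n(H)=\int P_{n'}\big(H(\tau\,\cdot)\big)\,dm(\tau)$, where $m$ is a positive measure on $(0,\infty)$.}

\pf For $\gamma>0$ we have $\Gamma(x)/\Gamma(x+\gamma)=\Gamma(\gamma)^{-1}\int_0^1v^{x-1}(1-v)^{\gamma-1}dv$. Applying this to both Gamma factors, we obtain $A_s(b,n)=A_s(b',n')\int\tau^s\,dm(\tau)$ for a positive measure $m$ independent of $s$. Both statements follow. \qed

Let $\omega\ne0$ be an algebraic Weyl tensor on $\R^b$, and set $\Omega_{ij}(y)=\omega_{ipjq}y_py_q$. Then $\Omega$ is harmonic, trace-free and divergence-free, and $\Omega y=0$. The tensors of type (T) with $l=2$ are the restrictions of such $\Omega$. On the span of $\Omega,r^2\Omega,r^4\Omega$, the form (2.6) has, up to a positive factor, the matrix
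$$\mathcal M(b,n)=\big((j+k)(jk+2b)A_{j+k}(b,n)\big)_{j,k\in\{2,4,6\}}.$$
Its leading $2\times2$ minor has the sign of
$$\Delta_2(b,n)=8(b+8)(n-8)-9(b+4)(n-10).$$
Expanding the determinant and removing positive factors, we find that $\det\mathcal M(29,n)$ has the sign of
\begin{align*}
\Delta_3(n)={}&\frac{48\cdot37^2\cdot47}{(n-10)(n-12)(n-14)}+\frac{120\cdot33\cdot35\cdot41}{(n-8)(n-10)(n-12)}-\frac{50\cdot35\cdot41^2}{(n-10)(n-12)^2}\\
&-\frac{54\cdot33\cdot37\cdot47}{(n-8)(n-12)(n-14)}-\frac{64\cdot33\cdot35\cdot37}{(n-8)(n-10)^2}.
\end{align*}
The values that we need are
\[
\begin{gathered}
\Delta_2(n,n)=54n-152-n^2>0\ \text{ for }25\le n\le51,\qquad \Delta_2(51,52)=-22,\\
\Delta_3(29)=\frac{59904}{3651515},\qquad \Delta_3(30)=-\frac{2279}{12960}.
\end{gathered}\tag{2.8}
\]

\stat{Proposition 2.9}{For $n\ge25$, the form $P$ is positive definite on $\cV_{D-1}$.}

\pf We treat one $\Theta$ at a time. By (2.4), the degrees $j\le D-1$ in which $\Theta$ occurs have the same parity. If there is only one such degree, positivity is clear from (2.5) and (A.3). This covers $n\ge52$, where $D-1=3$. The remaining cases of type (S) are treated in the appendix.

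Consider type (V), or type (T) with $l\ge3$. By (2.5) it is enough to show that $N=\big((j+k)A_{j+k}\big)$ is positive definite on the index set $\{3,5\}$ when $n\le51$, and on $\{4,6\}$ and $\{3,5,7\}$ when $n\le29$. By Lemma 2.7(a) we may take $n=51$ and $n=29$, respectively. On $\{j,j+2\}$ the condition is
$$\frac{(n-2+2j)(n-6-2j)}{(n-4-2j)(n+2j)}<\frac{j(j+2)}{(j+1)^2}.$$
It holds in both cases, as $\frac{55\cdot39}{41\cdot57}<\frac{15}{16}$ and $\frac{35\cdot15}{17\cdot37}<\frac{24}{25}$. On $\{3,5,7\}$, with $n=29$, the matrix $N$ is a positive multiple of
$$\begin{pmatrix}969&2244&5775\\2244&5775&17094\\5775&17094&59829\end{pmatrix}.$$
Its leading minors are $969$, $560439$ and $829870272$.

There remains type (T) with $l=2$. For $30\le n\le51$ the degrees are $2$ and $4$, and $\Delta_2(n,n)>0$. For $n=29$ the degrees are $2$, $4$ and $6$, and $\mathcal M(29,29)$ is positive definite by (2.8). Thus $P_{29}$ is positive on all non-zero divergence-free elements of $\cV_7$. Lemma 2.7(b) gives the same conclusion for $25\le n\le28$. \qed

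\sect{3. \ Polynomials with a translation-invariant leading term}

Let $b=24$, $29$ or $51$, according as $\ell=6$, $4$ or $2$. Write
$$y=(y',y'',t)\in\R^b\times\R^{n-b-1}\times\R,$$
and fix $\Omega=\Omega(y')\neq0$ as in section 2. A polynomial $H=f(|y'|^2,t)\,\Omega$ is called {\it admissible} if its degree is at most $D$. An admissible $H$ belongs to $\cV_D$ and satisfies
\[
\dv H=0,\qquad Hy=0,\qquad He_t=0,\tag{3.1}
\]
where $e_t$ is the unit vector along the $t$-axis. It is also invariant under the involution $\iota(y',y'',t)=(-y',-y'',t)$.

Put $Z_0=ZU$ and $Z_1=\partial_tU$, and define
$$F(H):=\Big(\int_{\R^n}|\partial H|^2UZ_0,\ \int_{\R^n}|\partial H|^2UZ_1\Big)\in\R^2.$$
We have $2UZ_0=(y\cdot\nabla+n-2)U^2$. If $\Phi$ is homogeneous of degree $s-2$, integration by parts gives
\[
\int\Phi\,(y\cdot\nabla+n-2)w=-s\int\Phi\,w.\tag{3.2}
\]
Hence the first component of $F(H)$ is $-\frac12P(H)$.

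\stat{Proposition 3.3}{There is an admissible $H^0$, with part of degree $D$ equal to
$$H^*:=|y'|^{D-2}\,\Omega,$$
such that the map $(\alpha,\beta)\mapsto F(H^0+\alpha\Omega+\beta t\Omega)$ vanishes at $(0,0)$ and has an invertible derivative there.}

\pf We first find an admissible $H$, even in $t$, with leading part $H^*$ and $P_n(H)<0$. By Lemma 2.7(b) it is enough to do this for $n=b+1$. Indeed, the lemma then gives $P_n(H(\tau\,\cdot))<0$ for some $\tau$, and we divide by $\tau^D$.

For $n=52$ and $n=30$, (2.8) shows that $P_n$ is negative at some $f(|y'|^2)\Omega$ of degree at most $D$. After a small change we may assume that the top coefficient of $f$ is non-zero, and we normalize it to one.

For $n=25$ we let the lower order terms depend on $t$. Decompose
$$|y'|^6=r^6\pi_0+r^4\pi_2+r^2\pi_4+\pi_6,$$
where $\pi_i$ is a homogeneous polynomial of degree $i$ in $y$, depending only on $|y'|^2$ and $t^2$, and $\pi_i\Omega$ is harmonic. On $S^{24}$ this is the expansion of $(1-t^2)^3$ in orthogonal polynomials for the weight $(1-t^2)^{13}$. The tensor $\pi_i\Omega$ is of type (T) with $l=i+2$. Let $e_i=\int_{S^{24}}|\pi_i\Omega|^2$. For the normalized weight, the moments of $1-t^2$ are $m_k=\prod_{i=0}^{k-1}\frac{28+2i}{29+2i}$. Therefore
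$$\frac{e_2}{e_0}=\frac{(m_4-m_1m_3)^2}{m_3^2\,(m_2-m_1^2)}=\frac{279}{17150}<0.0163,$$
$$\frac{e_4+e_6}{e_0}=\frac{m_6}{m_3^2}-1-\frac{279}{17150}<0.00016.$$
Take
$$H=\big[(-142+102r^2-20r^4+r^6)\,\pi_0+(18-\tfrac{19}2r^2+r^4)\,\pi_2+r^2\pi_4+\pi_6\big]\,\Omega.$$
Its leading part is $H^*$. The numbers $A_4,A_6,\dots,A_{16}$ are proportional to
$$1105,\quad1755,\quad3393,\quad8091,\quad24273,\quad94395,\quad498945.$$
With these values, consider the matrices $\frac14(j+k)(jk+\mu_l)A_{j+k}$.
\begin{itemize}
\item For $l=2$ we have $\mu_2=50$, and the value at $(-142,102,-20,1)$ is $-1055244$.
\item For $l=4$ we have $\mu_4=108$, and the value at $(18,-\frac{19}2,1)$ is $36867990$.
\item For $l=6$ and $l=8$, the entry with $j=k=8$ is at most $622683360$.
\end{itemize}
So, up to a positive factor,
$$P_{25}(H)\le-1055244\,e_0+36867990\,e_2+622683360\,(e_4+e_6)<-350000\,e_0.$$

We return to general $n$. Since $P(\Omega)>0>P(H)$, the quadratic $\alpha\mapsto P(H+\alpha\Omega)$ has two simple roots. For admissible $G$ that is even in $t$, parity gives
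$$F(G+\beta t\Omega)=\big(-\tfrac12P(G)-\tfrac12\beta^2P(t\Omega),\ 2\beta\Lambda(G)\big),$$
where $\Lambda(G):=\int\partial G\cdot\partial(t\Omega)\,UZ_1$. The functional $\Lambda$ is linear, and $\Lambda(\Omega)=\int t\,|\partial\Omega|^2U\partial_tU<0$. Thus $\Lambda(H+\alpha\Omega)\ne0$ for at least one of the two roots $\alpha$. For that root, take $H^0=H+\alpha\Omega$. \qed

\stat{Lemma 3.4}{The linearization of the Weyl tensor at the flat metric, in the direction $H^*$, is a non-zero homogeneous polynomial of degree $\ell$.}

\pf The linearized scalar curvature is zero. The linearized Ricci tensor is $-\frac12\Delta H^*$, which is a non-zero multiple of $S=|y'|^{D-4}\Omega$. Since $Sy=0$, we have
$$y_k(\partial_kS_{ij}-\partial_iS_{kj})=(D-1)S_{ij}\ne0.$$
So the linearized Cotton tensor is non-zero. It is a multiple of the divergence of the linearized Weyl tensor. \qed

\sect{4. \ Offset bubbles}

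Identify $S^n$, minus a pole, with $\R^n$ by stereographic projection. The involution $\iota$ becomes an isometry of $S^n$, whose fixed circle contains the $t$-axis. Let $h$ be a smooth, $\iota$-invariant, trace-free symmetric endomorphism field on $S^n$, and let $g=\exp h$ relative to the round metric. On $\R^n$ this metric is conformal to the matrix $\exp h$.

As usual we identify $H^1(S^n)$ with $\dot H^1(\R^n)$, and read $B_h$ as the difference between the bilinear forms of the conformal Laplacians of $g$ and of the round metric. Then
\[
|B_h(u,w)|\le C\|h\|_{C^2(S^n)}\|u\|\,\|w\|.\tag{4.1}
\]
By conformal invariance, (4.1) holds with the same constant in any coordinates $y=(x-x_*)/\lambda$. A weak solution of (1.1) is a positive function $u$ for which
$$\mathcal E_h(u;w):=\langle u,w\rangle+B_h(u,w)-n(n-2)\int u_+^p\,w$$
vanishes for all $w$.

\stat{Lemma 4.2}{Let $\|h\|_{C^2}\le\varepsilon_0(n)$. Fix $\varepsilon\in(0,1)$ and a bounded set of admissible polynomials. Suppose that, for a point $x_*$ on the $t$-axis and some $H$ in this set,
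$$h(x)=\kappa H\Big(\frac{x-x_*}\lambda\Big)\ \text{ for }|x-x_*|\le\rho,\qquad\text{where }\lambda=e^{-1/\rho},\ \ \kappa=\varepsilon\lambda^D.$$
Then, for small $\rho$, there are $\varphi\in\dot H^1$ and $\gamma=(\gamma_0,\gamma_1)\in\R^2$ such that, in the coordinates $y=(x-x_*)/\lambda$,
$$\mathcal E_h(U+\varphi;w)=\sum_{i=0,1}\gamma_i\,\frac{\langle Z_i,w\rangle}{\|Z_i\|^2}\qquad\text{for all }w\in\dot H^1.$$
For fixed $x_*$ and $\rho$, they depend continuously on $h\in C^2$. Uniformly as $\rho\to0$,
$$\|\varphi\|=o(\kappa),\qquad\gamma=-\frac{c_n}4\,\kappa^2\big(F(H)+o(1)\big).$$}

\pf Let $\chi$ be a radial cut-off function, equal to one for $|y|\le\rho/(2\lambda)$ and supported in $|y|\le\rho/\lambda$. Let $V$ denote any of $U,Z_0,Z_1$. We have $\|(1-\chi)V\|\le C(\lambda/\rho)^a=o(\kappa)$, because $D<a$.

The gradient of $\chi V$ lies in the span of $y$ and $e_t$. By (3.1),
$$B_h(\chi V,w)=c_n\int R_g\,\chi V\,w.$$
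On the support of $\chi$ we have $\kappa\jy^D\le C\rho^D$. So (2.1) and (3.1) give
$$R_g=-\tfrac14\kappa^2|\partial H|^2+O\big(\rho^D\kappa^2\jy^{2D-2}\big)=O\big(\rho^D\kappa\jy^{D-2}\big).$$
As $D<a$, the function $\jy^{D-n}$ is in $L^{2n/(n+2)}$. Together with (4.1), this yields
\[
|B_h(V,w)|\le o(\kappa)\,\|w\|.\tag{4.3}
\]
The locality of $B_h$ and (4.1) also give $B_h((1-\chi)U,Z_i)=O((\lambda/\rho)^{2a})=o(\kappa^2)$. Since $\jy^{2D+2-2n}$ is integrable, we obtain
\[
B_h(U,Z_i)=-\frac{c_n}4\,\kappa^2\Big(\int|\partial H|^2UZ_i+o(1)\Big).\tag{4.4}
\]

We work with $\iota$-invariant functions. Among them, the kernel of $\cL$ is spanned by the orthogonal functions $Z_0$ and $Z_1$. By (ii) and (4.1), the operator $\cL+B_h$ is uniformly invertible on their orthogonal complement if $\varepsilon_0$ is small. The contraction principle and (4.3) provide a unique small $\varphi$ in this complement that solves the projected equation. It is continuous in $h$, and $\|\varphi\|=o(\kappa)$. By invariance, the resulting identity holds for all $w$.

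Now take $w=Z_i$. This gives
$$\gamma_i=B_h(U,Z_i)+B_h(\varphi,Z_i)-n(n-2)\int\big[(U+\varphi)_+^p-U^p-pU^{p-1}\varphi\big]Z_i.$$
The second term is $o(\kappa^2)$ by (4.3). As $p<2$ and $|Z_i|\le CU$, the last term is bounded by $C\int U^{p-1}\varphi^2=o(\kappa^2)$. We conclude by (4.4). \qed

\sect{5. \ Construction}

We prove Theorem 1.3. The first step is to find an $\iota$-invariant trace-free field $h_0$ on $S^n$, equal to $H^*$ on $B_{1/2}\subset\R^n$, whose linearized Weyl tensor has a nowhere vanishing $\ell$-jet.

Let $h_1$ be a radial cut-off of $H^*$ that equals $H^*$ near $\overline B_1$. By Lemma 3.4 it has the required property on $\overline B_1$. Let $x\in S^n\setminus B_1$, and take a conformally flat chart centered at $x$. The linearized Weyl tensor of $\omega_{ipjq}y_py_q$ is a non-zero multiple of $\omega$. We cut off these tensors near $x$ and symmetrize them under $\iota$. If $x$ is a fixed point of $\iota$, we choose the chart so that $\iota$ is linear, and use only the Weyl tensors of its $(-1)$-eigenspace. In both cases the Weyl tensors realized at $x$ form a space of dimension greater than $n$.

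By compactness, there is a finite-dimensional space $E$ of invariant fields, vanishing on $B_{1/2}$, with the following property. At each $x\notin B_1$, the map that sends $v\in E$ to its linearized Weyl tensor at $x$ has rank greater than $n$. Consider the pairs $(x,v)$, with $x\notin B_1$, at which the linearized Weyl tensor of $h_1+v$ vanishes. They lie in countably many submanifolds of $S^n\times E$ of codimension $n+1$, so their projection to $E$ has measure zero. Choose a small $v$ outside this projection, and put $h_0=h_1+v$.

Fix a small $\varepsilon>0$. The metric $\exp(\varepsilon h_0)$ is as close to the round one as we wish, and
\[
\sum_{j\le\ell}|\nabla^jW|>0\quad\text{on }S^n.\tag{5.1}
\]

The second step is to insert the bubbles. Put
$$x_k=2^{-k}e_t,\qquad\rho_k=2^{-k-3},\qquad\lambda_k=e^{-1/\rho_k},\qquad\kappa_k=\varepsilon\lambda_k^D.$$
The balls $B(x_k,2\rho_k)$ are disjoint. For $z=(\alpha,\beta)\in\R^2$, write $H^z=H^0+\alpha\Omega+\beta t\Omega$. Let $J$ be the derivative of $z\mapsto F(H^z)$ at $z=0$. By Proposition 3.3 we can fix $\delta>0$ such that
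\[
|z-J^{-1}F(H^z)|\le\delta/2\qquad\text{for }|z|\le\delta.\tag{5.2}
\]
Let $\eta$ be a radial cut-off function, equal to one on $B_1$ and supported in $B_2$. For a sequence ${\bf z}=(z_k)_{k\ge k_0}$ with $|z_k|\le\delta$, define
\[
h_{\bf z}(x)=\varepsilon h_0(x)+\sum_{k\ge k_0}\kappa_k\,\eta\Big(\frac{x-x_k}{\rho_k}\Big)\,(H^{z_k}-H^*)\Big(\frac{x-x_k}{\lambda_k}\Big).\tag{5.3}
\]

The polynomial $H^{z_k}-H^*$ has degree at most $D-1$. So the $k$-th term of (5.3) has $C^m$-norm at most $C_m\lambda_k\rho_k^{-m}$, and the series converges in $C^\infty$, uniformly in ${\bf z}$. For large $k_0$, the metric $\exp h_{\bf z}$ is still close to the round one, and (5.1) still holds.

Because $H^*$ is homogeneous and independent of $t$, we have
$$\varepsilon H^*(x)=\kappa_kH^*\Big(\frac{x-x_k}{\lambda_k}\Big).$$
Hence $h_{\bf z}(x)=\kappa_kH^{z_k}((x-x_k)/\lambda_k)$ on $B(x_k,\rho_k)$. Lemma 4.2 applies on each of these balls, and gives $\varphi_k({\bf z})$ and $\gamma^k({\bf z})$. Consider the map
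$${\bf z}\longmapsto\Big(z_k+\frac4{c_n\kappa_k^2}\,J^{-1}\gamma^k({\bf z})\Big)_{k\ge k_0}.$$
It is continuous for the product topology. By Lemma 4.2 and (5.2), it sends the compact convex set $\{{\bf z}:|z_k|\le\delta\text{ for all }k\}$ into itself when $k_0$ is large. The Schauder--Tychonoff theorem provides a fixed point ${\bf z}$. At this point $\gamma^k=0$ for every $k$.

Let $g=\exp h_{\bf z}$. Each $U+\varphi_k$ defines a non-zero $u_k\in H^1(S^n)$ that solves
$$-\Delta_gu_k+c_nR_gu_k=n(n-2)(u_k)_+^p.$$
Since $R_g>0$, we have $u_k\ge0$. Regularity theory and the maximum principle show that $u_k$ is smooth and positive. Finally $\|\varphi_k\|\to0$, so the integral of $u_k^{p+1}$ over $B(x_k,\lambda_k)$ is bounded away from zero. The supremum of $u_k$ on this ball therefore tends to infinity, and the origin is a blow-up point. \qed

\sect{6. \ The vanishing condition}

We prove Theorem 1.4. Put $d=D-1$ and $\theta=1-\frac{2d}{n-2}\in(0,1)$. Suppose that $x_0$ is a blow-up point, and that $\nabla^jW_g(x_0)\ne0$ for some $j\le d-2=\ell-1$. We pass to subsequences freely and often omit the index $k$.

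\medskip\noindent{\it Choice of the bubble.} Start at a point $x$ near $x_0$ where $u_k$ is large. If $u_k>2u_k(x)$ somewhere within distance $u_k(x)^{-\theta/(n-2)}$ of $x$, move to such a point and repeat. The steps decrease geometrically, so the process stops, and the total displacement tends to zero with $k$.

Rescaling at the final point and using (i), we find local maximum points $x_k\to x_0$ with the following properties. The number $\lambda:=u_k(x_k)^{-1/a}$ tends to zero, $u_k\le3u_k(x_k)$ within distance $c\lambda^{\theta/2}$ of $x_k$, and the solutions rescaled by $\lambda$ converge to $U$ in $C^2_{\rm loc}$.

We pass to conformal normal coordinates at $x_k$ (\cite{Cao,G}; as in \cite{KMS}, all bounds are uniform in the center). The conformal factor is $1+O(|x|^2)$. The metric becomes $\exp h$, with $\tr h=0$ and $hx=0$. The Taylor polynomial of $h$ of degree $d$ belongs to $\cV_d$. Its coefficients cannot all tend to zero, for otherwise the $(d-2)$-jet of $W_g$ would vanish at $x_0$.

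Now rescale by $y=x/\lambda$, and keep the names $g$, $h$ and $u$. Let $\kappa$ be the norm of the rescaled Taylor polynomial, so that $c\lambda^d\le\kappa\le C\lambda^2$. Then $h/\kappa$ converges in $C^\infty_{\rm loc}$ to some non-zero $H\in\cV_d$. For $m\le3$ and $|y|\le c/\lambda$,
\[
|\partial^mh|\le C\kappa\jy^{d-m},\qquad|\partial^mh|\le C\lambda^2\jy^{2-m}.\tag{6.1}
\]
Also $u(0)=1$, $\nabla u(0)=0$, and $u\le4$ for $|y|\le c\lambda^{\theta/2-1}$.

Let $\rho$ be the largest number not exceeding $\lambda^{3\theta/4-1}$ such that $u\le2U$ on $B_\rho$. Then $\rho\to\infty$ and $\lambda\rho\to0$.

\stat{Lemma 6.2}{The difference $\varphi=u-U$ satisfies
$$\jy^m|\nabla^m\varphi|\le C\big(\kappa\jy^{d+2-n}+\rho^{2-n}\big)\qquad\text{on }B_{\rho/2},\quad m=0,1,2.$$}

\pf The argument is of the type introduced by Chen and Lin \cite{CL}. On radial functions $\Delta_g=\Delta$. Hence
$$\Delta_g\varphi-c_nR_g\varphi+V\varphi=c_nR_gU,\qquad V:=n(n-2)\frac{u^p-U^p}{u-U}.$$
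On $B_\rho$ we have $0\le V\le C\jy^{-4}$, $|R_g|\le C\lambda^2$ and $|R_gU|\le C\kappa\jy^{d-n}$. Put
$$\Psi=\kappa|y|^{d+2-n}+\rho^{2-n}\big(2+|y|^{-1}-\rho^{-2}|y|^2\big).$$
Then
$$-\Delta\Psi=d(n-2-d)\,\kappa|y|^{d-n}+\rho^{2-n}\big((n-3)|y|^{-3}+2n\rho^{-2}\big).$$
Since $\lambda\rho\to0$, there is a fixed $A$ such that, for large $k$,
$$-(\Delta_g-c_nR_g+V)\Psi\ge\kappa|y|^{d-n}\qquad\text{for }A\le|y|\le\rho.$$
Moreover $\Psi>0$ there, and $|\varphi|\le U\le\Psi$ on $\partial B_\rho$. By comparison,
$$|\varphi|\le C(1+K)\big(\kappa\jy^{d+2-n}+\rho^{2-n}\big)\ \text{ on }B_\rho,\qquad K:=\frac{\max_{\overline B_A}|\varphi|}{\kappa+\rho^{2-n}}.$$
If $K\to\infty$, then $\varphi/\max_{\overline B_A}|\varphi|$ converges to a bounded non-zero solution of $\cL\psi=0$ with $\psi(0)=0$ and $\nabla\psi(0)=0$. This contradicts (ii). So $K$ is bounded. The estimates for the derivatives follow from interior Schauder estimates on balls of radius $\jy/4$. \qed

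\noindent{\it The Pohozaev identity.} Multiply (1.1) by $Zu$ and integrate over $B_{\rho/2}$. Since $(g^{ij}-\delta_{ij})y_j=0$, we obtain
\[
\int_{\partial B_{\rho/2}}\Big[a\,u\,\partial_ru+r(\partial_ru)^2-\frac r2|\nabla u|^2+2a^2\,r\,u^{p+1}\Big]=B_h(u,Zu).\tag{6.3}
\]
From here on, $B_h$ is integrated over $B_{\rho/2}$ only.

\stat{Lemma 6.4}{$B_h(u,Zu)=\dfrac{c_n}8\,P(H)\,\kappa^2+o(\kappa^2+\rho^{2-n})$.}

\pf Write $u=U+\varphi$. As $U$ and $ZU$ are radial,
$$B_h(u,Zu)=c_n\int R_g\,UZU+c_n\int R_g\,(\varphi ZU+UZ\varphi)+B_h(\varphi,Z\varphi).$$
By Lemma 6.2 and the second bound in (6.1), the last term is at most $C(\lambda\rho)^2(\kappa^2+\rho^{2-n})$.

The function $\partial_i\partial_jh_{ij}$ has mean zero on each sphere about the origin, because $y\cdot\dv h=\dv(hy)-\tr h=0$. By (2.1) and dominated convergence, the first term is
$$c_n\kappa^2\int_{\R^n}R_2(H)\,UZU+o(\kappa^2).$$

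The integrand of the second term is bounded by
$$C\kappa^2\jy^{2d+2-2n}+C\kappa\rho^{2-n}\jy^{d-n}.$$
The first summand is integrable on $\R^n$. The second contributes at most $C\kappa\rho^{-a}\cdot\rho^{d-a}=o(\kappa^2+\rho^{2-n})$.

If $\kappa\le C\rho^{2-n}$, then $\kappa^2=o(\rho^{2-n})$, and the lemma follows. Otherwise we may assume that $\rho^{2-n}=o(\kappa)$. Then $\varphi/\kappa$ converges in $C^2_{\rm loc}$ to a function $z\in\dot H^1$ with $\cL z=-c_nU\delta^2H$. Thus $z+c_n\zeta_H$ lies in the kernel of $\cL$. Up to the permitted error, $B_h(u,Zu)$ equals $\kappa^2$ times
$$\frac{c_n}2\int R_2(H)\,(y\cdot\nabla+n-2)U^2+c_n\int\delta^2H\;(y\cdot\nabla+n-2)(Uz).$$

We apply (3.2) to the homogeneous components. The divergence term in $R_2(H)$ drops out, since $Hy=0$ and $U$ is radial. The kernel of $\cL$ does not contribute, since it involves only spherical harmonics of degree at most one. What remains is
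$$\frac{c_n}8\sum_{j,k}(j+k)\int\big(\partial H_j\cdot\partial H_k-2\dv H_j\cdot\dv H_k\big)U^2+c_n^2\sum_{j,k}j\int U\,\delta^2H_j\,\zeta_{H_k}.$$
The last integral is symmetric in $j$ and $k$, so the sum equals $\frac{c_n}8P(H)$. \qed

By Proposition 2.9 we have $P(H)>0$. The left side of (6.3) is $O(\rho^{2-n})$. Therefore $c\lambda^{2d}\le\kappa^2\le C\rho^{2-n}$, and so $\rho\le C\lambda^{\theta-1}$. This is smaller than $\lambda^{3\theta/4-1}$. By the definition of $\rho$,
\[
u(\rho\,y_k)=2U(\rho\,y_k)\qquad\text{for some unit vectors }y_k\to y_*.\tag{6.5}
\]

\noindent{\it The neck.} Let $v_k(y)=\rho^{n-2}u(\rho y)$. It is defined on balls that exhaust $\R^n$. For metrics $g_k$ that converge smoothly to the flat one, it solves
$$-\Delta_{g_k}v_k+c_nR_{g_k}v_k=n(n-2)\,\rho^{-2}v_k^p.$$
On $B_1$ we have $v_k\le2|y|^{2-n}$. By the weak Harnack inequality, $v_k$ is bounded in $L^q_{\rm loc}(\R^n)$ for some $q>1$. Hence $v_k$ converges weakly to a non-negative superharmonic function $G$ on $\R^n$. The convergence is in $C^2_{\rm loc}(B_1\setminus\{0\})$, where $G$ is harmonic.

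As $\kappa\rho^d\le C\rho^{d-a}\to0$, Lemma 6.2 shows that $G_0:=G-|y|^{2-n}$ is bounded near the origin. So $G_0$ is harmonic in $B_1$ and superharmonic on $\R^n$. Also $G_0\ge-|y|^{2-n}$, and the minimum principle gives $G_0\ge0$.

The left side of (6.3) equals
$$\rho^{2-n}\big(-2a^2\,|S^{n-1}|\,G_0(0)+o(1)\big).$$
Lemma 6.4, the inequality $P(H)>0$ and the bound $\kappa^2\le C\rho^{2-n}$ now give $G_0(0)\le0$. Hence $G_0\equiv0$.

It follows that the measures $\rho^{-2}v_k^p\,dy$ tend to zero away from the origin. On $B(\rho y_*,\rho/2)$ we have $u\le4$. Therefore
$$\int_{B(y_*,1/2)}\big(\rho^{-2}v_k^{p-1}\big)^{n/2}=\int_{B(\rho y_*,\rho/2)}u^{p+1}\le4\int_{B(\rho y_*,\rho/2)}u^p=4\int_{B(y_*,1/2)}\rho^{-2}v_k^p\longrightarrow0.$$
So near $y_*$ the function $v_k$ solves a linear equation whose potential tends to zero in $L^{n/2}$. Finitely many steps of Moser's iteration bound $v_k$ in $L^s(B(y_*,1/4))$, for any given finite $s$. By $W^{2,s}$-estimates, $v_k\to|y|^{2-n}$ uniformly near $y_*$. Thus $v_k(y_k)\to1$. But (6.5) says that $v_k(y_k)\to2$.

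This contradiction proves the first assertion of Theorem 1.4. The second follows from it by elliptic estimates. \qed

\sect{Appendix}

We compute $Q$ on tensors of type (S), and complete the proof of Proposition 2.9. Write $\mu=\mu_l$ and $\sigma=\mu/(n-1)$, and put
$$\tau=\ln r,\qquad\xi=\tanh\tau,\qquad q=1-\xi^2,\qquad\partial=d/d\tau.$$
We use the inner product $(f_1,f_2)=\int_\R f_1f_2\,(2\cosh\tau)^{-2a}d\tau$, for which $(r^j,r^k)=A_{j+k}$. Consider the operators
$$T=-\partial^2+2a\xi\partial+\mu-nq,\qquad\widetilde T=-\partial^2+2a\xi\partial+\mu+2aq.$$
Both are self-adjoint and positive definite, as $\mu\ge2n$. A direct computation gives $\cL(\psi UY)=r^{-2}(T\psi)\,UY$ for $\psi=\psi(\tau)$.

Let $\Theta$ be of type (S) with $\int|\Theta|^2=1$. The formulas of section 2 give
$$\int|\dv\Theta|^2=(n-2)(\sigma-1),\qquad\int(\dv\dv\Theta)^2=(n-2)(\sigma-1)\mu.$$
For $f=\sum c_jr^j$, with $2\le j<a$, we obtain
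\[
Q(f\Theta,f\Theta)=(f',f')+(\mu-4a\sigma)(f,f)+4a^2\sigma(\sigma-1)\,(f,T^{-1}f).\tag{A.1}
\]

Let $E=\xi\partial+\sigma+q$ and $E_1=\xi\partial+\sigma-q$. The adjoint of $E$ is $E^*=-\xi\partial+2a\xi^2+\sigma$. Using $\xi'=q$, $q'=-2\xi q$ and $\mu=(2a+1)\sigma$, one checks by comparing coefficients that
\[
ET=\widetilde TE_1,\qquad E^*E_1=\xi^2T+\sigma(\sigma-1),\qquad\sigma-\partial^2=\widetilde T-2aE.\tag{A.2}
\]
The first two identities give
$$(Ef,\widetilde T^{-1}Ef)=(f,\xi^2f)+\sigma(\sigma-1)(f,T^{-1}f).$$
Integration by parts gives $(f,Ef)=\big(f,(\frac12q+a\xi^2+\sigma)f\big)$. With the third identity in (A.2), these show that the right side of (A.1) equals $\big(\sigma f-f'',\widetilde T^{-1}(\sigma f-f'')\big)$. That is,
\[
Q(r^j\Theta,r^k\Theta)=(j^2-\sigma)(k^2-\sigma)K_{jk},\qquad K_{jk}:=(r^j,\widetilde T^{-1}r^k).\tag{A.3}
\]
For $j\ge l+2$ we have $j^2>\sigma$, so the diagonal entries are positive.

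By (2.4), two different degrees $j,k\le D-1$ occur only when $25\le n\le29$, $l\in\{2,3\}$, $j=l+2$ and $k=l+4$. In this case $P$ is positive definite provided that
$$\frac{K_{jj}K_{kk}}{K_{jk}^2}>\frac{(j+k)^2}{4jk},$$
and the right side is at most $25/24$. We have
$$\widetilde T\big[r^s(1+r^2)\big]=(\mu-\mu_s)\,r^s+\big(\mu+(s+2)(n-4-s)\big)\,r^{s+2}.$$
Take $s=l$ and $s=l+2$, and put $C_s=A_s+A_{s+2}$. This gives
$$K_{jj}=\frac{C_{2l+2}}{2(l+1)(n-4)},\qquad K_{jk}=\frac{C_{2l+4}}{2(l+1)(n-4)},$$
$$K_{kk}=\frac{C_{2l+6}+2(n+2l)K_{jk}}{2(l+2)(n-6)}.$$
Since $C_{s+2}/C_s=(n-2+s)/(n-6-s)$, we conclude that
\begin{align*}
\frac{K_{jj}K_{kk}}{K_{jk}^2}&=\frac{n-8-2l}{(l+2)(n-6)}\left[\frac{(l+1)(n-4)(n+2l+2)}{(n+2l)(n-10-2l)}+1\right]\\
&>\Big(1+\frac2{n-10-2l}\Big)\Big(1-\frac2{(l+2)(n-6)}\Big)\ \ge\ \frac{17}{15}\cdot\frac{37}{38}\ >\ \frac{25}{24}.
\end{align*}
This completes the proof of Proposition 2.9.

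\end{document}
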